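\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\A}{\mathscr{A}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Oo}{\Omega_\circ}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rd}{\mathrm{d}}

\begin{document}

\title{The Classification of Ultraviolet Finite Deformations of
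Conformal Nets on the De Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct and classify the ultraviolet finite deformations of a rational
conformal field theory on the two-dimensional de Sitter space. Every real
combination of scalar primary fields of dimensions $0<d<1$ defines, at any
coupling strength, a Haag-Kastler net with a unique de Sitter vacuum.
Conversely, if no current has an identically vanishing charge (as in the minimal
and the Wess-Zumino-Witten models), there are no other ultraviolet finite
deformations. In particular, these form a finite-dimensional vector space.
\end{abstract}

\section{Introduction}

According to the renormalization group, a quantum field theory is specified by a
conformal field theory, which governs its short distance behaviour, and by
finitely many coupling constants, one for each relevant field \cite{Z}. This
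picture makes two claims. The first is that each choice of couplings defines a
theory. The second is that \emph{nothing else does}: a local, covariant
modification of the dynamics which is harmless at short distances has to be
generated by a relevant field. The second claim cannot even be formulated in a
Lagrangian setting. It needs a notion of deformation which does not mention
fields.

On de Sitter space such a notion has been provided by J\"akel and Mund
\cite{JM}. One keeps the time-zero algebras and the rotations of a given net,
picks a new vector $\Omega$, and declares the modular group of $\Omega$ for a
wedge to be the new boost. If the result is a representation of the Lorentz
group with finite speed of light, one obtains a new Haag-Kastler net. Their
example is the $\mathscr{P}(\varphi)_2$ model of \cite{BJM}, and they leave
open which vectors $\Omega$ are admissible. J\"akel and Tanimoto \cite{JT}
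proposed to start from a conformal net instead of the free field, and to add a
primary field to the boost generators. For charged fields of the $U(1)$-current
with scaling dimension below $1/2$ they showed that the modified generators are
densely defined and obey the Lorentz relations in a weak sense. The
representation, the net and the vacuum were not constructed.

In this work we prove both claims for rational conformal nets, in the regime
where no renormalization is required. We call a deformation \emph{ultraviolet
finite} if the two vacua have finite relative entropies in a wedge and the new
boost generator has finite matrix elements between states of finite mean energy.
Theorem~\ref{th:HK} associates such a deformation, satisfying all the axioms
of~\cite{JM}, to every real vector $v$ of conformal energy strictly between $0$
and~$1$. Theorem~\ref{th:class} shows, under a mild condition on the currents,
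that every ultraviolet finite deformation arises in this way from exactly one
$v$. Thus the Ising model admits precisely one family of them, the one generated
by a magnetic field.

Particular perturbations have been constructed before by other means, for
instance the sine-Gordon model (see \cite{BR}) and the Euclidean Ising model in
a magnetic field \cite{CGN}. The convergence of the Euclidean perturbation
series for strongly relevant perturbations was studied in \cite{CF}. The closest
relatives of our classification seem to be the theorems of Powers~\cite{Po} and
Baumann~\cite{Ba}, who showed that canonical commutation relations together
with regularity severely restrict the interaction of a Wightman field.

Our starting point is a sharp bound on the low energy matrix elements of bounded
operators localized in a small region. Its proof uses the semigroup of annuli
\cite{Ne} and an idea of Henriques and Tener \cite{HT}, who obtain the fields of
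a chiral net by rotating bounded operators around a Euclidean point. The bound
allows us to approximate a primary field by bounded local operators, in the
spirit of \cite{FH,FJ,Bo}. For $d<1$ the time-ordered exponentials of the
approximants become causal and covariant \emph{in norm}, so no Trotter formula
is needed. The vacuum is found by bounding the interaction by the relative
entropy; its rotation invariance is then automatic. For the converse, we observe
that a boost generator carries momentum $\pm1$. It can therefore be recovered
from its commutator with the momentum density, and this commutator is a
point-like field. Regularity eliminates most candidates for this field. The
remaining unwanted ones are incompatible with modular theory at the edges of the
wedge.

\section{Conformal Nets}
\label{sec:2}

We denote points of the Einstein cylinder $\mathbb{R}\times S^1$ by
$x=(t,\psi)$, and set $u_\pm=t\pm\psi$, $o=(0,0)$ and $\Sigma_0=\{t=0\}$. For a
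non-dense open interval $I\subset S^1$, $\cO_I$ is the double cone with base
$I\subset\Sigma_0$, and $I'$ is the complementary interval. A conformal
transformation $\gamma$ acts by $u_\pm\mapsto\gamma_\pm(u_\pm)$; it is
\emph{spatial} if it preserves $\Sigma_0$. Spatial transformations are
identified with diffeomorphisms of $S^1$. In the coordinates
$y_\pm=2\tan(u_\pm/2)$, the M\"obius group $G$ of the cylinder contains
\[
 D(\ell_+,\ell_-)\colon y_\pm\mapsto\ell_\pm y_\pm\,,\qquad
 D(\ell)\doteq D(\ell,\ell)\,,\qquad \tau_y\colon y_\pm\mapsto y_\pm\pm y\,.
\]
On $\Sigma_0$ we also use the coordinate $y=2\tan(\psi/2)$.

The de Sitter space of radius one is the strip $|t|<\pi/2$ with the metric
$(\cos t)^{-2}(\rd t^2-\rd\psi^2)$. Its isometry group $SO_0(1,2)\subset G$ is
generated by the rotations $R(\alpha)$ and the boosts
$\Lambda_1(s)=D(e^s,e^{-s})$. The latter preserve the wedge
$W_1=\cO_{(0,\pi)}$. We will also need the wedge $W_0=\cO_{(-\pi/2,\pi/2)}$.

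Let $(\A_\circ,U_\circ,\Oo)$ be an irreducible, diffeomorphism covariant local
net on the cylinder in the sense of \cite{KL}, acting on a Hilbert space $\cH$.
In particular, $U_\circ(\gamma)$ commutes with $\A_\circ(\cO)$ if $\gamma$ is
the identity on $\cO$. We write
$\gamma(A)=U_\circ(\gamma)AU_\circ(\gamma)^*$, $\M_j=\A_\circ(W_j)$ and
$\omega_\circ=\langle\Oo,\,\cdot\;\Oo\rangle$. The Virasoro generators are
$L_n^\pm$, and
\[
 H=L_0^++L_0^-,\qquad P=L_0^+-L_0^-,\qquad
 \cQ=\dom H^{1/2},\qquad \cD=\bigcap_k\dom H^k .
\]
The spectrum of $P$ is contained in $\mathbb Z$. Continuous forms on $\cQ$ or
$\cD$ are regarded as operators into the antiduals $\cQ^*$ or $\cD^*$.

\begin{definition}
The net $\A_\circ$ is called \emph{rational} if $H$ has compact resolvent and
$e^{2\pi iH}$ has finite spectrum.
\end{definition}

We assume this from now on. It is weaker than the usual meaning of the word, and
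it holds for the unitary minimal models \cite{KL} and for the Wess-Zumino-Witten
models obtained by the Longo-Rehren construction \cite{LR}. We will use the
following facts.

\begin{itemize}
\item[F1.] \emph{(Modular structure \cite{BGL,KL}).} The double cone algebras
are factors with cyclic and separating vector $\Oo$. They are continuous from
the inside, and $\A_\circ(\cO_I)'=\A_\circ(\cO_{I'})$. The modular operator of
$(\M_1,\Oo)$ is $e^{-2\pi K_\circ}$, where
$e^{isK_\circ}=U_\circ(\Lambda_1(s))$, and the modular conjugation $\Theta$
implements $\vartheta(t,\psi)=(-t,-\psi)$. The modular objects $\Delta_0$, $J_0$
of $(\M_0,\Oo)$ are obtained by a rotation. Hence $\Theta=e^{i\pi P}J_0$, and
$\Theta$ commutes with $H$ and $\Delta_0$.

\item[F2.] \emph{(The Schroer-Wiesbrock identity \cite{BDL}, applied to both
chiral factors).} For $\eta\in\dom\Delta_0^{1/4}$ and $0<\ell_\pm\le1$,
\begin{equation}\label{radial}
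 \Delta_0^{1/4}U_\circ(D(\ell_+,\ell_-))\,\eta
 =\ell_+^{L_0^+}\ell_-^{L_0^-}\Delta_0^{1/4}\eta\,.
\end{equation}

\item[F3.] \emph{(The stress tensor \cite{GW,TL,Ca}).} The smeared Virasoro
fields $T_\pm(f)$, normalized by $T_\pm(1)=L_0^\pm$, map $\dom H^{k+1}$ to
$\dom H^k$, with a norm bounded by some $C^N$-norm of $f$. They satisfy
\[
 [iT_\pm(f),iT_\pm(g)]=iT_\pm(f'g-fg')+\mathrm{const}\int(f'''+f')g\,.
\]
For real $f$ they are essentially self-adjoint on $\cD$, and their (ordered)
exponentials act smoothly on $\cD$, preserve $\cQ$ and implement the
corresponding flows. With $\check f(u)=f(-u)$ we set
\[
 T(f)=T_+(f)+T_-(\check f)\,,\qquad P(f)=T_+(f)-T_-(\check f)\,,
\]
and we identify $f$ with the vector field $f\partial_\psi$. Then
$K_\circ=T(\sin)$, the $P(f)$ generate the spatial transformations, and
$\gamma(T(f))=T(\gamma_*f)+\mathrm{const}$ for spatial $\gamma$.

\item[F4.] \emph{(The quantum energy inequality \cite{FeH}).} For $f>0$ one has
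$T_\pm(f)\ge-C\int(f+f'^2/f)$. Since $f'^2\le2f\|f''\|_\infty$, it follows that
$T(f)\ge-C\|f\|_{C^2}$ for $f\ge0$.
\end{itemize}

Two consequences should be noted. Firstly, if $I$ is a union of intervals $I_k$,
then the algebras $\A_\circ(\cO_{I_k})$ generate $\A_\circ(\cO_I)$. Indeed, by
duality and fragmentation the algebra they generate contains $U_\circ(\gamma)$
for all spatial $\gamma$ supported in~$I$, and these move any compact
subinterval into $I_1$. We refer to this as \emph{additivity}.

Secondly, call a bounded operator $A$ \emph{smooth} if $\gamma\mapsto\gamma(A)$
is smooth in norm on $G$. Smooth operators preserve $\cQ$ and $\cD$, and they
form a strongly dense $*$-subalgebra of each $\A_\circ(\cO)$. Applied to $\Oo$,
this subalgebra gives a dense subspace of $\cD$. For if $\eta\in\cD^*$
annihilates it, then by positivity of $H$ the vector $e^{-H}\eta$ is orthogonal
to $\A_\circ(\cO_1)\Oo$ for a smaller double cone $\cO_1$.

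The first part of the next definition is the scheme of \cite{JM}, as formulated
for conformal nets in \cite{JT}. We write $\Ent\ge0$ for Araki's relative
entropy of states on~$\M_1$.

\begin{definition}\label{def:def}
A \emph{deformation} of $\A_\circ$ is a rotation invariant unit vector $\Omega$
in the natural positive cone of $(\M_1,\Oo)$, cyclic and separating for $\M_1$,
with the following properties. There is a continuous unitary representation $U$
of $SO_0(1,2)$ with
\[
 U(R(\alpha))=U_\circ(R(\alpha))\,,\qquad
 U(\Lambda_1(s))=\Delta_\Omega^{-is/2\pi}\,,
\]
where $\Delta_\Omega$ is the modular operator of $(\M_1,\Omega)$, and $U$ has
\emph{finite speed of light}:
\begin{equation}\label{fsl}
 U(\Lambda)\A_\circ(\cO_I)U(\Lambda)^*\subset\A_\circ(\cO_J)
 \qquad\text{whenever }\Lambda\cO_I\subset\cO_J\,.
\end{equation}
The deformation is \emph{ultraviolet finite} if, with
$\omega=\langle\Omega,\,\cdot\;\Omega\rangle$,
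\begin{itemize}
\item[$a.)$] $\Ent(\omega|\omega_\circ)$ and $\Ent(\omega_\circ|\omega)$ are
finite;
\item[$b.)$] $s\mapsto\langle\chi,U(\Lambda_1(s))\xi\rangle$ is differentiable
at $s=0$ for all $\chi,\xi\in\cQ$.
\end{itemize}
\end{definition}

The space of couplings will be the finite-dimensional real vector space
\[
 \cV\doteq\bigl\{v\in 1_{(0,1)}(H)\cH\mid\Theta v=v\bigr\}\,.
\]
An eigenvector of $H$ with eigenvalue $d\in(0,1)$ is automatically a scalar
primary vector, \emph{i.e.}, $L_0^\pm v=\frac d2v$ and $L_n^\pm v=0$ for $n>0$.

\section{Energy Bounds}
\label{sec:3}

For $B\in\M_0$ we put $B_\ell=D(\ell)(B)$. This operator is localized in
$|t|+|\psi|<2\ell$. We say that $B$ has \emph{order} $\kappa$ if the spectral
support of $\Delta_0^{1/4}B\Oo$ with respect to $H$ lies in $[\kappa,\infty)$.

\begin{theorem}\label{th:bound}
If $B\in\M_0$ has order $\kappa\ge0$, then
\[
 \|e^{-\epsilon H}B_\ell\,e^{-\epsilon H}\|
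 \le C_\kappa\|B\|\,(\ell/\epsilon)^\kappa\,,\qquad 0<\ell,\epsilon\le1\,.
\]
\end{theorem}

This will follow from the Schwarz lemma in the variable $\ell$. We first show
that $\ell$ can be made complex.

\begin{lemma}\label{lm:annuli}
For every $R>0$ there are $c,C>0$ such that, for $0<\epsilon\le1$ and
$B\in\M_0$, the function $F(s)=e^{-\epsilon H}B_{e^s}e^{-\epsilon H}$ extends
holomorphically to the half-strip $\Re s<\log(c\epsilon)$, $|\Im s|<R$, where it
is bounded by $C\|B\|$.
\end{lemma}

\begin{proof}
For small $c$ there is a smooth $\chi\colon[0,\infty)\to[0,1]$ which equals $1$
on $[0,c]$, vanishes on $[e^{-R}/8,\infty)$ and satisfies
$|\rho\chi'(\rho)|\le1/(2R)$. For complex $|s|<R$ and $z=u+i\tau$, with
$u\in S^1$ and $0\le\tau\le\epsilon$, put
\[
 \Phi_s(z)=2\arctan\bigl(w\,e^{s\chi(|w|/\epsilon)}\bigr)\,,\qquad
 w=\tan(z/2)\,,
\]
if $|z|\le\epsilon/2$, and $\Phi_s(z)=z$ otherwise. In the coordinate $\log w$
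the Jacobian of this map is $\Re(1+s\rho\chi'(\rho))\ge1/2$, where
$\rho=|w|/\epsilon$. Therefore
\[
 X=\partial_\tau\Phi/\partial_u\Phi\,,\qquad Y=\partial_s\Phi/\partial_u\Phi
\]
are smooth, holomorphic in $s$, and satisfy $\Im X\ge1/C$,
$|\partial_u^kX|\le C_k\epsilon^{-k}$ and $|Y|\le C\epsilon$. For
$|z|\ge\epsilon/2$ we have $X=i$ and $Y=0$. Equality of the mixed derivatives of
$\Phi$ gives
\begin{equation}\label{flat}
 \partial_sX=\partial_\tau Y+X'Y-XY'\,.
\end{equation}

Let $L(f)=T_+(f)+T_-(f)$, and let $A(\tau_1,\tau_2)$, $\tau_1\le\tau_2$, solve
\[
 \partial_{\tau_1}A=-iL(X_{\tau_1})A\,,\qquad
 \partial_{\tau_2}A=A\,iL(X_{\tau_2})\,,\qquad A(\tau,\tau)=1\,.
\]
To construct $A$, compress the generators to the finite-dimensional spaces
$H\le N$. By F4 their real parts $-L(\Im X_\tau)$ are at most $C/\epsilon$, so
the solutions are bounded independently of $N$, $s$ and $\epsilon$. Since
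$[(1+H)^k,L(f)]$ is bounded relative to $(1+H)^k$, they are also bounded on each
$\dom H^k$, uniformly in $N$. By Duhamel's formula they converge. The limit is
uniformly bounded, holomorphic in $s$, preserves $\cD$ and solves the equations
there.

By F3 and \eqref{flat}, on $\cD$,
\[
 \partial_\tau\bigl[A(0,\tau)\,iL(Y_\tau)A(\tau,\epsilon)\bigr]
 =A(0,\tau)\bigl(iL(\partial_sX_\tau)+\zeta(\tau,s)\bigr)A(\tau,\epsilon)\,,
\]
where the scalar $\zeta=\mathrm{const}\int(X'''+X')Y\,\rd u$ is $O(1/\epsilon)$.
Integrating over $\tau$, we find that
\[
 A_s\doteq\exp\Bigl(\int_0^s\!\!\int_0^\epsilon\zeta\,\rd\tau\,\rd s'\Bigr)
 A(0,\epsilon)
\]
is uniformly bounded and obeys $\partial_sA_s=-iL(Y_0)A_s$, with
$A_0=e^{-\epsilon H}$. For real $s$ the vector field $Y_0$ is real. Hence
$A_s=U_s^*e^{-\epsilon H}$, where the unitary $U_s$ implements
$u_\pm\mapsto\Phi_s(u_\pm)$. This transformation agrees with $D(e^s)$ on
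$D(c\epsilon)W_0$. For real $\sigma\le\log(c\epsilon)$ and real $|s|<R$ we
therefore have
\[
 F(\sigma+s)=(A_{\bar s})^*B_{e^\sigma}A_s\,.
\]
The right hand side is holomorphic in the disc $|s|<R$, and the extensions
belonging to different $\sigma$ agree on the overlaps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bound}]
Let $z_1,\dots,z_m$ be the eigenvalues of $e^{2\pi iH}$, and apply the lemma
with $R=2\pi(m+1)$. Let $\nu$ be a compactly supported complex measure on
$|\Im s|<R$ which annihilates $e^{\mu s}$ for every eigenvalue $\mu\ge\kappa$ of
$H$. We claim that
\begin{equation}\label{relation}
 \int F(\sigma+s)\,\rd\nu(s)=0\qquad\text{for }\sigma\ll0\,.
\end{equation}
Let $C_1,C_2$ be localized in $|t|+|\psi-\pi|<1/2$, put
$t_0=\frac\pi2-\frac12>1$, and consider
\[
 f(t_1,t_2,s)=\langle C_1\Oo,e^{it_1H}B_{e^s}e^{it_2H}C_2\Oo\rangle\,,
 \qquad|t_j|<t_0\,,\quad s<0\,.
\]
This function has a bounded extension to $\Im t_j>0$. The translates of $C_j$
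stay in $\M_0'$, so \eqref{radial} gives
\begin{equation}\label{dirichlet}
 f(t_1,t_2,s)=\langle\Delta_0^{-1/4}C\Oo,\,e^{sH}\Delta_0^{1/4}B\Oo\rangle
\end{equation}
with some $C=C(t_1,t_2)\in\M_0'$ of norm at most $\|C_1\|\|C_2\|$. Thus $f$ also
has a bounded extension to $\Re s<0$. In the variables
$w_j=\log\frac{t_0+t_j}{t_0-t_j}$ and $w_3=\log(-s)$ these three domains are
strips. The Malgrange-Zerner flat tube theorem \cite{Ep} extends $f$
holomorphically to the tube over their convex hull,
\[
 \Im w_1>0\,,\qquad\Im w_2>0\,,\qquad \Im w_1+\Im w_2+2|\Im w_3|<\pi\,.
\]
At $t_j=i\epsilon$ one has $\Im w_j<\pi/2$. For $\sigma\ll0$, the function
$\int f(t_1,t_2,\sigma+s)\,\rd\nu(s)$ is therefore holomorphic in a tube which
contains the point $t_1=t_2=i\epsilon$. Its real boundary values vanish by
\eqref{dirichlet}, so it vanishes identically. As the vectors $C_j\Oo$ are
dense, \eqref{relation} follows.

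Let $\mathsf S$ be the shift $s\mapsto s+2\pi i$. By \eqref{relation} and
analyticity, $\prod_j(\mathsf S-z_j)F=0$. Hence $F=\sum_jF_j$, where
\[
 F_j=\prod_{k\ne j}\frac{\mathsf S-z_k}{z_j-z_k}\,F\,,\qquad
 \mathsf SF_j=z_jF_j\,.
\]
The last relation extends $F_j$ to the half-plane $\Re s<\log(c\epsilon)$, with
a bound $C\|B\|$. There it has a Laurent expansion in the exponentials
$e^{\mu s}$ with $e^{2\pi i\mu}=z_j$. The coefficients with $\mu<\kappa$ are
integrals of the form \eqref{relation}, so they vanish. The maximum principle
yields $\|F_j(\log\ell)\|\le C\|B\|(\ell/c\epsilon)^\kappa$ for
$\ell<c\epsilon$. For $\ell\ge c\epsilon$ the assertion is trivial.
\end{proof}

Next we integrate over the circle. Here locality produces a cancellation.

\begin{lemma}\label{lm:form}
Let $0<\theta<1$, $\kappa\ge\theta/(1-\theta)$ and $0<\ell\le b\le1$. Let
$B(\psi)\in\M_0$ be a measurable family of self-adjoint contractions of order
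$\kappa$, vanishing outside an interval of length $b$. Then
$Y=\int R(\psi)\bigl(B(\psi)_\ell\bigr)\,\rd\psi$ satisfies
\[
 \|(1+bH)^{-1/2}\,Y\,(1+bH)^{-1/2}\|\le C\,b\,(\ell/b)^\theta .
\]
\end{lemma}

\begin{proof}
Put $\rho=b(\ell/b)^\theta$, so that $\ell\le\rho\le b$ and
$(\ell/\rho)^\kappa\le\rho/b$. Let $\Pi$ be the projection onto $H\le1/\rho$,
and denote the integrand by $Y_\psi$. We have $\|Y\|\le b$, and
$\|\Pi Y\Pi\|\le C\rho$ by Theorem~\ref{th:bound}. Since
$\|(1+bH)^{-1/2}(1-\Pi)\|^2\le\rho/b$, it remains to show that
$\|Y\Pi\|^2\le Cb\rho$.

Let $\xi=\Pi\xi$ be a unit vector and let $\psi,\psi'$ be at distance at least
$6\rho$. For real $|t|<2\rho$, locality gives
\[
 f(t)\doteq\langle\xi,e^{itH}Y_\psi e^{-itH}Y_{\psi'}\xi\rangle
 =\langle\xi,Y_{\psi'}e^{itH}Y_\psi e^{-itH}\xi\rangle\,.
\]
The two expressions extend to the lower and the upper half-plane, respectively,
so $f$ is holomorphic in the disc $|t|<2\rho$. On the circle $|t|=\rho$,
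Theorem~\ref{th:bound} with $\epsilon=|\Im t|/2$ gives
$|f(t)|\le C(\ell/|\Im t|)^{2\kappa}$. As $\log|f|$ is subharmonic and
$\log|\sin|$ is integrable, $|f(0)|\le C(\ell/\rho)^{2\kappa}$. The remaining
pairs $(\psi,\psi')$ have measure at most $12b\rho$. Thus
$\|Y\xi\|^2\le12b\rho+C\rho^2$.
\end{proof}

Now fix $v\in\cV$ with $Hv=dv$. Choose $\theta\in(d,1)$ and
$\kappa\ge\max\{1,\theta/(1-\theta)\}$. The vectors $\Delta_0^{1/4}B\Oo$, with
$B\in\M_0$ smooth and self-adjoint, form a dense real subspace of the
$J_0$-invariant vectors. As $1_{[0,\kappa)}(H)$ has finite rank, there is such
a $B$ with
\[
 1_{[0,\kappa)}(H)\,\Delta_0^{1/4}B\Oo=v\,.
\]
After averaging we may assume that $\Theta B\Theta=B$. We set
\[
 \varphi_{\ell_+,\ell_-}\doteq(\ell_+\ell_-)^{-d/2}D(\ell_+,\ell_-)(B)
\]
and denote by $\varphi_{\ell_+,\ell_-}(x)$ its image under the translation of
the cylinder which maps $o$ to $x$. Given a pair $a=(a_+,a_-)$ of functions with
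values in a compact subset of $(0,\infty)$, we put
\[
 \varphi^a_\ell(x)\doteq\varphi_{\ell a_+(x),\,\ell a_-(x)}(x)\,,\qquad
 \varphi^a_\ell(f)\doteq\int f(\psi)\,\varphi_\ell^a(0,\psi)\,\rd\psi\,.
\]
The operator $\varphi^a_\ell(x)$ has norm $O(\ell^{-d})$, vanishing vacuum
expectation value, and is localized within a distance $O(\ell)$ of $x$.

For $\gamma$ in a compact subset of $G$, at distance $|\gamma|$ from the
identity, and for $\ell_\pm$ comparable to $\ell$, we have
\begin{equation}\label{cov}
 \bigl\|\gamma\bigl(\varphi_{\ell_+,\ell_-}(x)\bigr)
 -(\gamma_+'\gamma_-')^{d/2}\,
 \varphi_{\gamma_+'\ell_+,\gamma_-'\ell_-}(\gamma x)\bigr\|
 \le C|\gamma|\,\ell^{1-d}\,.
\end{equation}
Indeed, up to translations of the cylinder $\gamma$ is the product of
$D(\gamma_+',\gamma_-')$ and a special conformal transformation with parameters
$O(|\gamma|)$. Moving the latter through $D(\ell_+,\ell_-)$ multiplies its
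parameters by $\ell_\pm$, and $B$ is smooth.

\begin{proposition}\label{pr:field}
For bounded real $f$ there is a form $\varphi_v(f)$ on $\cQ$, independent of
$a$, with the following property. If $f$ is supported in an interval of length
$b\le1$ and $\ell a_\pm\le b$, then
\begin{equation}\label{conv}
 \bigl\|(1+bH)^{-1/2}\bigl(\varphi^a_\ell(f)-\varphi_v(f)\bigr)
 (1+bH)^{-1/2}\bigr\|\le C\|f\|_\infty\,b^{1-d}(\ell/b)^{\theta-d}.
\end{equation}
The same bound holds for the derivative of $\varphi_\ell^a(f)$ along a bounded
variation of $a$. Moreover, $\varphi_{\ell,\ell}$ converges to a form
$\varphi_v$ on $\cD$, and $\varphi_v(f)=\int f(\psi)R(\psi)(\varphi_v)\,\rd\psi$.
\end{proposition}

\begin{proof}
Suppose that $\ell_\pm,\ell'_\pm\le\ell$ are all comparable to $\ell$. By
\eqref{radial}, the difference
$\varphi_{\ell_+,\ell_-}-\varphi_{\ell'_+,\ell'_-}$ equals $\ell^{-d}B'_\ell$,
where $B'\in\M_0$ has order $\kappa$ and norm $O(1)$. The same is true for
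$\ell_\pm\partial_{\ell_\pm}\varphi_{\ell_+,\ell_-}$. Apply Lemma~\ref{lm:form}
and sum over the scales $2^{-j}\ell$. For the last statement use instead that
$\|(1+H)^{-\kappa-1}B'_\ell(1+H)^{-\kappa-1}\|\le C\ell^\kappa$, which follows
from Theorem~\ref{th:bound} by a dyadic decomposition of the spectrum of $H$.
\end{proof}

In particular, $\varphi_v(f)\colon\cQ\to\cQ^*$ is a norm limit of bounded
operators, and hence compact.

Finally, we replace $H$ by a local energy. The use of diffeomorphisms for this
purpose is borrowed from \cite{CTW}. Let
$\tilde\varphi_\ell(f)=\int f(y)\,\tau_y(\varphi_{\ell,\ell})\,\rd y$. These
approximants are exactly covariant under dilations:
\begin{equation}\label{scale}
 D(b)\bigl(\tilde\varphi_\ell(f)\bigr)
 =b^{d-1}\tilde\varphi_{b\ell}\bigl(f(\cdot/b)\bigr)\,.
\end{equation}
Fix $h\in C_0^\infty(-5,5)$ with $0\le h\le1$ and $h=1$ on $[-4,4]$.

\begin{proposition}\label{pr:local}
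For every $\delta>0$ there is a constant $C_\delta$ such that
\[
 \pm\tilde\varphi_\ell(f)\le\delta\,T(h\partial_y)+C_\delta
\]
for all $\ell\le1$ and all real $f$ with $|f|\le1_{[-1,1]}$.
\end{proposition}

\begin{proof}
For $b\le1/2$ we have
\begin{equation}\label{global}
 \pm D(b)\bigl(\tilde\varphi_\ell(f)\bigr)\le\delta\,bH+C_\delta\,.
\end{equation}
For $\ell\ge\ell_0$ this holds because the left hand side has norm at most
$C\ell_0^{-d}$. For $\ell<\ell_0$ we compare with the case $\ell=\ell_0$, using
\eqref{scale}, \eqref{cov} and \eqref{conv}. The difference is at most
$C\ell_0^{\theta-d}(1+bH)+C$, and it suffices to choose $\ell_0$ small.

The dilation $D(b)$ maps $(1+b^2y^2/4)\partial_y$ to $b\partial_\psi$. Consider
the positive vector field
\[
 X_b=h\,(1+b^2y^2/4)\,\partial_y+\eta\,(1-h)\,\partial_\psi\,,\qquad 0<\eta\le1\,.
\]
The period of its flow is at most $C/\eta$ and diverges as $\eta\to0$. For small
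$b$ we can thus choose $\eta=\eta(b)$ such that the period is $2\pi/b$. Then
$\eta(b)\to0$, and $X_b\to h\partial_y$ in $C^\infty$ as $b\to0$. The
diffeomorphism $\gamma_b$ which fixes $0$ and maps $X_b$ to $b\partial_\psi$
agrees with $D(b)$ on $|y|\le4$. We may therefore replace $D(b)$ by $\gamma_b$
in \eqref{global}. Now $\gamma_b^{-1}(bH)=T(X_b)+c_b$. The infimum of the
spectrum of this operator is zero, so $c_b\le C$ by F4. Let $b\to0$ in
expectation values on $\cD$.
\end{proof}

\begin{remark}\label{rm:sum}
A general $v\in\cV$ is a finite sum of eigenvectors $v_k$ with eigenvalues
$d_k$, and we put $\varphi_v=\sum\varphi_{v_k}$. The next two sections are
written for a single eigenvector. In general, $g\varphi$ is to be read as
$\sum g_k\varphi_{v_k}$, with each $g_k$ transforming according to its own
$d_k$, and the exponent $d$ in the error terms is the largest $d_k$. No other
change is needed.
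\end{remark}

\section{Nets of Local Algebras}
\label{sec:4}

Let $X(x)$ be a measurable family of self-adjoint operators, vanishing outside a
fixed compact set $\mathcal K$. Suppose that $X(x)$ has norm $O(\ell^{-d})$ and
is localized within a distance $O(\ell)$ of $x$. Any measurable real function
whose level sets have measure zero orders the points of $\mathcal K$, and
defines a unitary ordered exponential of $-i\int X$, with later points standing
to the left.

\begin{lemma}\label{lm:order}
Suppose that all pairs of points which are arranged differently by two such
orders satisfy $|t-t'|\le q\operatorname{dist}(\psi,\psi')$, where
$q\le q_0<1$. Then the two ordered exponentials differ in norm by at most
$Cq\,\ell^{2-2d}$.
\end{lemma}

\begin{proof}
Choose $N$ independent, uniformly distributed points $x_j\in\mathcal K$. The
expectation of the ordered product of the unitaries
$\exp(-i|\mathcal K|X(x_j)/N)$ converges to the ordered exponential, as one sees
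by expanding each factor to first order. The two products are related by
adjacent transpositions, one for each pair which is arranged differently. Hence
the difference is bounded by the integral of $\|[X(x),X(x')]\|$ over these
pairs. By locality the integrand vanishes outside a set of measure
$O(q\ell^2)$.
\end{proof}

We write $\approx$ for equality up to $O(\ell^{1-d})$ in norm. Let $g$ be a real
test function on the cylinder and let $a$ be smooth. By a \emph{surface} we mean
the graph $t=F(\psi)$ of a function with Lipschitz constant less than one. Let
$S^a_\ell(g,F)$ be the exponential of $-i\int_{t<F}g\,\varphi_\ell^a$, ordered
by $t$. By the lemma, we may always let the points below a surface precede those
above it. Applying this to $\min(F_1,F_2)$, we obtain
\begin{equation}\label{between}
 Z_\ell(F_2,F_1)\doteq S^a_\ell(g,F_2)S^a_\ell(g,F_1)^*\approx S_+S_-^*\,,
\end{equation}
where $S_+$ and $S_-$ are the ordered exponentials over $F_1<t<F_2$ and
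$F_2<t<F_1$. For $\gamma\in G$ we put
$(\gamma_*g)(\gamma x)=(\gamma'_+\gamma'_-)^{d/2-1}g(x)$, and we abbreviate
$\Sigma_s=\Lambda_1(s)\Sigma_0$.

\begin{proposition}\label{pr:Z}
For $\Sigma\in G\Sigma_0$, the operators $S_\ell^a(g,\Sigma)$ converge strongly,
as $\ell\to0$, to a unitary $S(g,\Sigma)$ which is independent of $a$ and maps
$\cQ$ onto $\cQ$. The unitaries
$Z_g(\Sigma',\Sigma)\doteq S(g,\Sigma')S(g,\Sigma)^*$ depend only on the values
of $g$ between the two surfaces, and have the following properties:
\begin{itemize}
\item[$i.)$] (Covariance).
$\gamma(Z_g(\Sigma',\Sigma))=Z_{\gamma_*g}(\gamma\Sigma',\gamma\Sigma)$ for
$\gamma\in G$, and $\Theta Z_g(\Sigma',\Sigma)\Theta=
Z_{g\circ\vartheta}(\vartheta\Sigma',\vartheta\Sigma)$. The map
$\gamma\mapsto Z_g(\gamma\Sigma_0,\Sigma_0)$ is strongly continuous.
\item[$ii.)$] (Finite Speed of Light). If $\gamma\cO_I\subset\cO_J$, then
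$\Ad Z_g(\gamma\Sigma_0,\Sigma_0)^*$ maps $\A_\circ(\gamma\cO_I)$ into
$\A_\circ(\cO_J)$, and this map depends only on $g|_{\cO_J}$.
\item[$iii.)$] (The Generator). For $\chi,\xi\in\cQ$,
\[
 \partial_s\langle\chi,Z_g(\Sigma_s,\Sigma_0)\xi\rangle\big|_{s=0}
 =-i\langle\chi,\varphi_v(g(0,\cdot)\sin)\,\xi\rangle\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We start with $\Sigma=\Sigma_0$ and follow the method of Kisy\'nski \cite{Ki}.
If $t_0<0$ lies below the support of $g$, then
$S^a_\ell(g,\Sigma_0)=u_\ell(0,t_0)e^{-it_0H}$, where $u_\ell$ is the propagator
of $H+V_\ell(t)$ and $V_\ell(t)=\varphi_\ell^{a(t,\cdot)}(g(t,\cdot))$. The
bounded perturbation $V_\ell(t)$ is smooth in norm. By
Proposition~\ref{pr:field},
\[
 \pm V_\ell(t)\le\tfrac12H+C\,,\qquad\pm\partial_tV_\ell(t)\le C(H+1)
\]
uniformly in $\ell$. Gronwall's inequality for the expectation value of
$H+V_\ell(t)+C+1$ shows that $u_\ell$ and $u_\ell^*$ are uniformly bounded on
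$\cQ$. Duhamel's formula then gives
\[
 \|u_\ell-u_{\ell'}\|_{\cQ\to\cQ^*}\le
 C\sup_t\|V_\ell(t)-V_{\ell'}(t)\|_{\cQ\to\cQ^*}\,.
\]
This estimate also compares different choices of $a$ and $g$. Since
$\|\xi\|^2\le\|\xi\|_\cQ\|\xi\|_{\cQ^*}$, both $u_\ell$ and $u^*_\ell$ converge
strongly. The limit is unitary, bounded on $\cQ$ together with its inverse,
independent of $a$ and continuous in $g$.

For $\gamma\in G$, the orders defined by $t$ and by $t\circ\gamma^{-1}$ satisfy
the hypothesis of Lemma~\ref{lm:order}, because both functions have timelike
gradients. Near the identity one can take $q=O(|\gamma|)$. Together with
\eqref{cov} this gives
\begin{equation}\label{Scov}
 \bigl\|\gamma\bigl(S^a_\ell(g,\Sigma)\bigr)
 -S^{a'}_\ell(\gamma_*g,\gamma\Sigma)\bigr\|\le C|\gamma|\,\ell^{1-d}\,,
 \qquad a'_\pm(\gamma x)=\gamma'_\pm a_\pm(x)\,.
\end{equation}
Convergence for general $\Sigma$, covariance under $G$ and continuity follow.
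The statement on the dependence on $g$ follows from \eqref{between}. Conjugation
by $\Theta$ turns $S^1_\ell(g,\Sigma)$ into the adjoint of the ordered
exponential for $g\circ\vartheta$ over the future of $\vartheta\Sigma$. Up to
$\approx$, this is $S^1_\ell(g\circ\vartheta,\vartheta\Sigma)$ multiplied from
the right by a unitary independent of $\Sigma$. This completes the proof of
$i.)$.

For property $ii.)$ we may assume, by continuity from the inside, that the
closure of $\gamma\cO_I$ lies in $\cO_J$. Let $\gamma\Sigma_0$ be the graph of
$F$. Choose $q<1$ and $\delta>0$ such that
$f(\psi)=\max\{0,q\operatorname{dist}(\psi,J')-\delta\}$ exceeds $|F|$ on the
closed base of $\gamma\cO_I$, and let $F_1=\max\{-f,\min\{F,f\}\}$. Then
$Z_\ell(F,0)=Z_\ell(F,F_1)Z_\ell(F_1,0)$. The surfaces $F$ and $F_1$ agree near
the closed base of $\gamma\cO_I$, so the closure of the region between them is
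space-like to the closure of $\gamma\cO_I$. By \eqref{between}, the first factor
commutes with $\A_\circ(\gamma\cO_I)$ up to $\approx$. The region between $F_1$
and $0$ is relatively compact in $\cO_J$. Hence the second factor is, up to
$\approx$, an element of $\A_\circ(\cO_J)$ determined by $g|_{\cO_J}$.

To prove property $iii.)$, let $(g_s,a_s)$ be the image of $(g,1)$ under
$\Lambda_1(-s)$, and consider the matrix elements on $\cQ$ of
\[
 w_\ell(s)=e^{isK_\circ}S_\ell^{a_s}(g_s,\Sigma_0)\,e^{-isK_\circ}\,.
\]
They are differentiable at $s=0$. The derivative is the sum of
$i[K_\circ,S^1_\ell(g,\Sigma_0)]$ and the Duhamel term
$-i\int_{t_0}^0 u_\ell(0,t)\,\partial_sV_\ell(t)\,u_\ell(t,t_0)e^{-it_0H}\rd t$.
The same formula holds for the limit $w(s)=S(g,\Sigma_s)$. The propagators
converge weakly on $\cQ$, and by Proposition~\ref{pr:field} the forms
$\partial_sV_\ell(t)$ converge in norm to the compact form
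$\varphi_v(\partial_sg_s(t,\cdot))$. Thus $w_\ell'(0)\to w'(0)$ weakly. On the
other hand, $\Sigma_s$ is the graph of $s\sin\psi+O(s^2)$. For fixed $\ell$, the
function $s\mapsto S^1_\ell(g,\Sigma_s)$ therefore has the norm derivative
$-i\varphi^1_\ell(g(0,\cdot)\sin)S^1_\ell(g,\Sigma_0)$ at zero. By \eqref{Scov},
this differs from $w'_\ell(0)$ by $O(\ell^{1-d})$. Let $\ell\to0$.
\end{proof}

From now on $g=(\cos t)^{d-2}$. This function is invariant under $SO_0(1,2)$,
and corresponds to a constant coupling on de Sitter space. It can be cut off
outside a slab containing the surfaces in question. We set
\[
 U_v(\Lambda)\doteq Z_g(\Lambda\Sigma_0,\Sigma_0)^*\,U_\circ(\Lambda)\,,\qquad
 \Lambda\in SO_0(1,2)\,.
\]

\begin{corollary}\label{co:U}
$U_v$ is a continuous unitary representation which agrees with $U_\circ$ on the
rotations, satisfies \eqref{fsl} and preserves $\cQ$. The boosts
$U_v(\Lambda_1(s))$ commute with $\Theta$, and
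\begin{equation}\label{generator}
 \partial_s\langle\chi,U_v(\Lambda_1(s))\xi\rangle\big|_{s=0}
 =i\langle\chi,(K_\circ+\varphi_v(\sin))\,\xi\rangle\,,\qquad\chi,\xi\in\cQ\,.
\end{equation}
\end{corollary}

\begin{proof}
The group law follows from covariance and the identity
$Z_g(\Sigma'',\Sigma')Z_g(\Sigma',\Sigma)=Z_g(\Sigma'',\Sigma)$. The reflection
$\vartheta$ preserves $g$ and each $\Sigma_s$. For \eqref{generator}, observe
that if a family of unitaries $u_s$ with $u_0=1$ is weakly differentiable on
$\cQ$ at zero, then
\begin{equation}\label{half}
 \|(u_s-1)\xi\|^2=\|(u_s^*-1)\xi\|^2=-2\Re\langle\xi,(u_s-1)\xi\rangle=o(s)\,,
 \qquad\xi\in\cQ\,,
\end{equation}
since this function has a minimum at $s=0$. Hence the product of two such
families is weakly differentiable, and the derivatives add.
\end{proof}

The double cones and wedges of de Sitter space are the regions $\Lambda\cO_I$
with $|I|<\pi$ and $|I|=\pi$, respectively.

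\begin{definition}
For double cones and wedges we set
\[
 \A_v(\Lambda\cO_I)\doteq U_v(\Lambda)\A_\circ(\cO_I)U_v(\Lambda)^* .
\]
To any other open region we assign the von Neumann algebra generated by the
algebras of the double cones it contains.
\end{definition}

By \eqref{fsl}, this assignment is well defined and preserves inclusions.

\section{The Haag-Kastler Axioms}
\label{sec:5}

It remains to find the vacuum. We recall some facts from Araki's perturbation
theory \cite{Ar,OP}. Let $\omega$ be a faithful normal positive functional on
$\M_1$ and $\Psi$ a cyclic and separating vector. The relative modular operator
$\Delta_{\omega,\Psi}$ implements the modular group of $\omega$ on $\M_1$, acts
like $\Delta_\Psi$ on $\M_1'$, and satisfies
$\|\Delta_{\omega,\Psi}^{1/2}\Psi\|^2=\omega(1)$. For $Y=Y^*\in\M_1$ there is a
perturbed functional $\omega^Y$ with
$\log\Delta_{\omega^Y,\Psi}=\log\Delta_{\omega,\Psi}+Y$. It satisfies
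$\Ent(\sigma|\omega^Y)=\Ent(\sigma|\omega)-\sigma(Y)$ and
\begin{equation}\label{gibbs}
 \log\omega^Y(1)=\max_\sigma\bigl(\sigma(Y)-\Ent(\sigma|\omega)\bigr)
 \le\log\omega(e^Y)\,.
\end{equation}
The maximum is over normal states, and is attained at $\omega^Y/\omega^Y(1)$.
Moreover, $\Ent$ is jointly weakly lower semicontinuous.

Let $m=h(y-8)\partial_y$. The operator $T(m)$ is bounded below and affiliated
with~$\M_1$.

\begin{lemma}\label{lm:entropy}
There is a constant $C$ such that
\[
 2\pi\,\sigma(Y)\le\Ent(\sigma|\omega_\circ)+C
\]
for all normal states $\sigma$ and all $Y=Y^*\in\M_1$ with $Y\le T(m)$. If a
rotation invariant unit vector $\Omega$ has finite entropy relative to
$\omega_\circ$, then $\Omega\in\cQ$.
\end{lemma}

\begin{proof}
On $(0,\pi)$ the vector field $\sin\psi\,\partial_\psi=y\partial_y$ is conjugate
to $y\partial_y-m$, by a map which is the identity near $y=0$ and a dilation
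near $y=\infty$. Extend this map to a diffeomorphism $\gamma$ of $S^1$, and put
$\Psi=U_\circ(\gamma)\Oo$. The modular operator of $(\M_1,\Psi)$ is
$e^{-2\pi K_1}$ with $K_1=T(\gamma_*\sin)+\mathrm{const}$. Let $K_2$ be the
closure of $K_1+T(m)$. Its flow agrees with that of $K_\circ$ on $W_1$, and with
that of $K_1$ on the opposite wedge. As $\M_1$ is a factor,
$e^{-2\pi K_2}=c\,\Delta_{\omega_\circ,\Psi}$ for some $c>0$.

The operators $Y_n=\min\{T(m)-Y,n\}\in\M_1$ are positive, so \eqref{gibbs} gives
$\|e^{-\pi(K_1+Y_n)}\Psi\|\le1$. Now $K_1+Y_n\to K_2-Y$ on the core $\cD$, and
hence in the strong resolvent sense. By Fatou's lemma for the spectral measures,
\[
 c\,\omega_\circ^{2\pi Y}(1)=\|e^{-\pi(K_2-Y)}\Psi\|^2\le1\,.
\]
The first assertion follows from \eqref{gibbs}.

Applied to truncations of $T(m)$, it shows that $\Omega\in\dom N^{1/2}$, where
$N=T(m)+c'\ge0$. The compression of $N$ to the rotation invariant vectors is
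$\bar mH+c'$, with $\bar m>0$ the mean of $m$. For
$\xi=1_{[0,n]}(H)\Omega$ we therefore have
\[
 \|N^{1/2}\xi\|^2=\langle\xi,(\bar mH+c')\xi\rangle=\langle N\xi,\Omega\rangle
 \le\|N^{1/2}\xi\|\,\|N^{1/2}\Omega\|\,.
\]
So $\langle\xi,H\xi\rangle$ is bounded uniformly in $n$.
\end{proof}

\begin{proposition}\label{pr:KMS}
The automorphisms $\alpha_s=\Ad U_v(\Lambda_1(s))$ of $\M_1$ admit a normal KMS
state $\omega_v$ at inverse temperature $2\pi$, and both
$\Ent(\omega_v|\omega_\circ)$ and $\Ent(\omega_\circ|\omega_v)$ are finite.
\end{proposition}

\begin{proof}
Let $\chi\in C_0^\infty(0,\infty)$, $0\le\chi\le1$. For $\ell$ small, depending
on $\chi$, the operator
\[
 V=\tilde\varphi_\ell\bigl(y\,(1+y^2/4)^{d-2}\chi\bigr)
\]
belongs to $\M_1$; it is an approximant of $\varphi_v(\chi\sin)$. Split the
half-line into the intervals $q^n[7,9)$, where $q=9/7$. By \eqref{scale},
\[
 V=\sum_nD(q^n)\bigl(\tilde\varphi_{q^{-n}\ell}(f_n)\bigr)\,,\qquad
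 |f_n|\le Cq^{-(2-d)|n|}\,1_{[7,9]}\,.
\]
The dilations preserve $\M_1$ and $\omega_\circ$. Apply
Proposition~\ref{pr:local}, translated by $\tau_8$ and with $\delta$ small, and
then Lemma~\ref{lm:entropy} to each term. This gives
\[
 2\pi|\sigma(V)|\le\tfrac12\Ent(\sigma|\omega_\circ)+C\,,
\]
with $C$ independent of $\sigma$, $\chi$ and $\ell$. Let $\omega_{\chi,\ell}$ be
the normalization of $\omega_\circ^{-2\pi V}$. It is a KMS state for
$\Ad e^{is(K_\circ+V)}$. Since $\omega_\circ(V)=0$, \eqref{gibbs} implies
\[
 \Ent(\omega_{\chi,\ell}|\omega_\circ)\le2C\,,\qquad
 \Ent(\omega_\circ|\omega_{\chi,\ell})=\log\omega_\circ^{-2\pi V}(1)\le C\,.
\]

Let $\mathcal S$ be the set of normal states obeying these two bounds. By
\eqref{gibbs}, $k\sigma(Y)\le2C+\log\omega_\circ(e^{kY})$ for
$\sigma\in\mathcal S$ and all $k>0$. Hence $\sigma(Y_j)\to0$ uniformly on
$\mathcal S$ whenever $Y_j\ge0$ is a bounded net tending strongly to zero. It
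follows that all weak$^*$ limit points of $\mathcal S$ are normal. So
$\mathcal S$ is weakly compact in the predual, and thus sequentially compact. It
also follows that the KMS identity
\[
 \int f(s)\,\sigma(A\alpha_s(A'))\,\rd s
 =\int f(s+2\pi i)\,\sigma(\alpha_s(A')A)\,\rd s\,,\qquad\hat f\in C_0^\infty\,,
\]
passes to the limit along any sequence for which the states converge weakly in
$\mathcal S$ and the operators $\alpha_s(A')$ converge $*$-strongly.

We first let $\ell\to0$. Extend $\chi$ to $W_1$ as a boost invariant function,
and by zero to the rest of de Sitter space. For $s>0$, the unitary
$e^{isK_\circ}e^{-is(K_\circ+V)}$ is an exponential over the part of $W_1$
between $\Sigma_0$ and $\Sigma_s$, ordered by the boost parameter. By
\eqref{cov} its integrand is $\approx\chi g\varphi^a_\ell$ for a smooth $a$. The
boost parameter has a timelike gradient in $W_1$, and the integrand is supported
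in a compact subset, so Lemma~\ref{lm:order} allows us to order by $t$ instead.
By \eqref{between} the unitary converges to $Z_{\chi g}(\Sigma_s,\Sigma_0)$. For
$s<0$ the same argument applies to its adjoint. Thus there is a KMS state
$\omega_\chi\in\mathcal S$ for
$\alpha^\chi_s=\Ad\bigl(Z_{\chi g}(\Sigma_s,\Sigma_0)^*e^{isK_\circ}\bigr)$.

Next let $\chi=1$ on $[1/n,n]$ and $n\to\infty$. If $A'\in\A_\circ(\cO_I)$ with
$\bar I\subset(0,\pi)$, then Proposition~\ref{pr:Z}~$ii.)$ shows that, for each
$s$, eventually $\alpha_s^\chi(A')=\alpha_s(A')$. A limit point
$\omega_v\in\mathcal S$ therefore satisfies the KMS identity for all these $A'$.
By normality and Kaplansky's theorem, it does so on $\M_1$.
\end{proof}

Let $\Omega_v$ be the vector in the natural positive cone which represents
$\omega_v$.

\begin{theorem}\label{th:HK}
For every rational conformal net and every $v\in\cV$, the vector $\Omega_v$ is
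an ultraviolet finite deformation, with representation $U_v$. The net $\A_v$
satisfies the following axioms:
\begin{itemize}
\item[$i.)$] (Isotony). $\A_v(\cO_1)\subset\A_v(\cO_2)$ if $\cO_1\subset\cO_2$.
\item[$ii.)$] (Locality). Algebras of space-like separated regions commute.
\item[$iii.)$] (Covariance).
$U_v(\Lambda)\A_v(\cO)U_v(\Lambda)^*=\A_v(\Lambda\cO)$.
\item[$iv.)$] (Existence and Uniqueness of the Vacuum). Up to a factor,
$\Omega_v$ is the only vector invariant under $U_v$, or even under the boosts
$U_v(\Lambda_1(s))$. On every wedge algebra it is a KMS state at inverse
temperature $2\pi$ for the boosts of that wedge.
\item[$v.)$] (Additivity). A wedge algebra is generated by the algebras of the
double cones in the wedge. The Lorentz transforms of any double cone algebra
generate $\mathscr B(\cH)$.
\item[$vi.)$] (Time-slice axiom). If $I$ is an interval on a geodesic Cauchy
surface and $\Xi\subset I''$ is a neighbourhood of $I$ in its causal completion,
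then $\A_v(\Xi)=\A_v(I'')$.
\end{itemize}
\end{theorem}

\begin{proof}
Isotony has already been noted, and covariance holds by definition. For locality
we may assume that one of the regions is $\cO_I$. The other one then lies in
$\cO_{I'}$, and we apply \eqref{fsl}. Properties $v.)$ and $vi.)$ reduce by
covariance to regions based on $\Sigma_0$. There they follow from the additivity
of $\A_\circ$, from $\M_1\vee\M_1'=\mathscr B(\cH)$, and from the inclusion
$\A_v(I'')\subset\A_\circ(\cO_I)$ provided by \eqref{fsl}.

A normal KMS state on a factor is faithful. So $\Omega_v$ is cyclic and
separating, with modular conjugation $\Theta$. By the KMS condition,
$\Delta_{\Omega_v}^{is/2\pi}U_v(\Lambda_1(s))$ lies in $\M_1'$. It commutes
with $\Theta$, and is therefore a real scalar. By continuity it equals one. In
particular, $\Omega_v$ is invariant under the boosts. By Mautner's lemma, a
vector fixed by the boosts is fixed by the two horospheric subgroups, which the
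boosts contract as $s\to\pm\infty$. These subgroups generate $SO_0(1,2)$. Thus
$\Omega_v$ is invariant under $U_v$, and the KMS condition holds for all wedges.
Corollary~\ref{co:U} and Proposition~\ref{pr:KMS} now show that $\Omega_v$ is an
ultraviolet finite deformation.

It remains to prove uniqueness. By the Reeh-Schlieder theorem of Borchers and
Buchholz \cite[Theorem 3.1]{BB}, the properties established so far imply that
$\Omega_v$ is cyclic for every double cone algebra. Hence it is separating for
every $\A_\circ(\cO_J)$. By the mean ergodic theorem, the boost invariant
vectors are limits of vectors $A\Omega_v$ with $A\in\M_1$ fixed by all
$\alpha_s$. Such a vector is rotation invariant, again by Mautner's lemma. For
small $\beta$ the operator $R(\beta)(A)-A$ lies in some $\A_\circ(\cO_J)$ and
annihilates $\Omega_v$, so it vanishes. Consequently
$A=R(\pi)(A)\in\M_1\cap\M_1'=\mathbb C$.
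\end{proof}

\begin{remarks}\quad
\begin{itemize}
\item[$i.)$] There is no restriction on the size of $v$. For a de Sitter space
of radius $r$ one replaces $v$ by $r^{2-H}v$.
\item[$ii.)$] Finiteness of the spectrum of $e^{2\pi iH}$ was used only in
Theorem~\ref{th:bound}, and only on a $G$-invariant subspace containing $B\Oo$.
In the models of \cite{JT} one can average $B$ over the global $U(1)$ symmetry,
so that it carries only the charges $\pm\alpha$ of the perturbing field. On
these sectors $H\in\alpha^2+\mathbb N_0$. Hence Theorem~\ref{th:HK} also applies
to these models, for all $d=\alpha^2\in(0,1)$, rational or not.
\end{itemize}
\end{remarks}

\section{The Classification}
\label{sec:6}

A \emph{point field} is a continuous form $E$ on $\cD$ which commutes with the
smooth elements of $\A_\circ(\cO_I)$ whenever $0\notin\bar I$. We write
$E(f)=\int f(\psi)R(\psi)(E)\,\rd\psi$. The Lie algebra $\mathfrak g$ of $G$
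acts on point fields by commutators. We call $E$ \emph{quasi-primary} with
weights $h_\pm$ if it commutes with the special conformal transformations and
$D(\ell_+,\ell_-)(E)=\ell_+^{h_+}\ell_-^{h_-}E$. It is \emph{chiral} if one of
the weights is zero. A \emph{current} $j$ is a sum of two quasi-primary fields
with weights $(1,0)$ and $(0,1)$, and $j(1)$ is its \emph{charge}.

\begin{theorem}\label{th:class}
Let $\A_\circ$ be a rational conformal net in which every non-zero current has a
non-zero charge. Then $v\mapsto\Omega_v$ is a bijection from $\cV$ onto the set
of all ultraviolet finite deformations of $\A_\circ$.
\end{theorem}

The proof rests on three lemmas. The first describes all point fields.

\begin{lemma}\label{lm:point}
\quad
\begin{itemize}
\item[$i.)$] For every point field $E$ there is a unique vector $\xi(E)$ of
bounded energy such that
\[
 \langle C\Oo,E\Oo\rangle=\langle\Delta_0^{-1/4}C\Oo,\xi(E)\rangle
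\]
for all smooth $C\in\M_0'$. The map $\xi$ is injective, $\xi(\varphi_v)=v$ and
$\xi(\Theta E\Theta)=\Theta\xi(E)$. If $E$ is hermitian, then
$J_0\xi(E)=\xi(E)$.
\item[$ii.)$] Every point field is a finite sum of terms $(\ad H)^k(\ad P)^lE$
with $E$ quasi-primary. A quasi-primary field with $h_\pm=0$ commutes with
$L_0^\pm$.
\item[$iii.)$] If $E\ne0$ is quasi-primary, then
$E\Oo=e^{L_{-1}^++L_{-1}^-}w$ in $\cD^*$, where $w\ne0$ is a lowest weight
vector for $\mathfrak g$ with the same weights.
\end{itemize}
\end{lemma}

\begin{proof}
For $i.)$ we may assume that $E$ is hermitian. Smear $E$ in time with a real
mollifier supported in $(-\epsilon,\epsilon)$, and call the result $E_\epsilon$.
Then $E_\epsilon\Oo\in\cH$ has norm $O(\epsilon^{-k})$ for some $k$. Its scalar
product with $C\Oo$ is real for every self-adjoint $C$ in the commutant of
$\A_\circ(D(2\epsilon)W_0)$. By modular theory,
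$\eta_\epsilon=U_\circ(D(2\epsilon))^*E_\epsilon\Oo$ therefore lies in the
closure of $\{A\Oo\mid A=A^*\in\M_0\}$. It follows that
$\Delta_0^{1/4}\eta_\epsilon$ is $J_0$-invariant and has norm at most
$\|\eta_\epsilon\|$. By \eqref{radial},
\[
 \Delta_0^{1/4}E_\epsilon\Oo=(2\epsilon)^H\Delta_0^{1/4}\eta_\epsilon\,.
\]
The component of this vector with $H\ge k+1$ tends to zero. The other component
lies in a finite-dimensional space. It converges, because the scalar products
with the total set of vectors $\Delta_0^{-1/4}C\Oo$ converge. The limit is
$\xi(E)$.

If $\xi(E)=0$, then
$\langle C_1\Oo,EC_2\Oo\rangle=\langle C_2^*C_1\Oo,E\Oo\rangle=0$ for smooth
$C_j\in\M_0'$. These vectors are dense in $\cD$, so $E=0$. The two formulas
follow from \eqref{radial} and F1.

For $ii.)$, let $Y\in\mathfrak g_{\mathbb C}$. The function
$t\mapsto\Delta_0^{it}Y\Delta_0^{-it}\in\mathfrak g_{\mathbb C}$ is entire; let
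$Y^c$ be its value at $t=-i/4$. Continuing the identity
\[
 \langle\Delta_0^{it}[Y^*,C]\Oo,\xi\rangle
 =\langle\Delta_0^{it}C\Oo,\Delta_0^{it}Y\Delta_0^{-it}\xi\rangle
\]
to this point gives $\xi([Y,E])=Y^c\xi(E)$. By \eqref{radial}, the automorphism
$Y\mapsto Y^c$ maps the generators of the dilations to multiples of $L_0^\pm$.
Hence it maps the special conformal generators to multiples of $L_1^\pm$, and
the generators $\partial_{y_\pm}$ to multiples of $L^\pm_{-1}$. The range of
$\xi$ is a submodule of the vectors of bounded energy, and thus a direct sum of
irreducible lowest weight modules. So the point fields are spanned by the
$y_\pm$-derivatives of quasi-primary ones. Since $\partial_{u_\pm}$ differs from
$\partial_{y_\pm}$ by a special conformal generator, an induction on the number
of derivatives allows us to use $\ad H$ and $\ad P$ instead. A lowest weight
vector of weight zero is invariant under the corresponding chiral factor.

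For $iii.)$, note that $E\Oo$ is annihilated by the special conformal generators
$2L_0^\pm-L_1^\pm-L_{-1}^\pm$. In each irreducible subrepresentation these
equations are recursion relations. They determine the solution from its lowest
component $w$, and are solved by $e^{L_{-1}^++L_{-1}^-}w$. This is an
eigenvector of the dilations with the weights of $w$. Finally, $E\Oo\ne0$ by
$i.)$.
\end{proof}

From $\Theta=e^{i\pi P}J_0$ we see that a hermitian quasi-primary field obeys
\begin{equation}\label{pct}
 \Theta E\Theta=(-1)^{h_+-h_-}E\,.
\end{equation}

Now let $\Omega$ be an arbitrary ultraviolet finite deformation. By the uniform
boundedness principle, the derivative in Definition~\ref{def:def}~$b.)$ is of
the form $i\langle\chi,K\xi\rangle$, with $K$ a bounded hermitian form on $\cQ$.
We put
\[
 V\doteq K-K_\circ\,.
\]

\begin{lemma}\label{lm:density}
There are $v\in\cV$ and a current $j$ such that
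\[
 V=\varphi_v(\sin)+j(\cos)+V'\,,
\]
where $V'$ is a finite sum of terms $E(e^{\pm i\psi})$, with $E$ a chiral
quasi-primary field of weight at least two.
\end{lemma}

\begin{proof}
\emph{The form $V$ has momentum $\pm1$.} Let $\Lambda_2$ be the boost obtained
from $\Lambda_1$ by the rotation $R(\pi/2)$. For small $s$,
\[
 R(\alpha)\Lambda_1(s)R(-\alpha)=\Lambda_1\bigl(s\cos\alpha+O(s^2)\bigr)\,
 \Lambda_2\bigl(s\sin\alpha+O(s^2)\bigr)\,R\bigl(O(s^2)\bigr)\,.
\]
Apply $U$ and differentiate on $\cQ$, using \eqref{half}. This gives
$R(\alpha)(K)=\cos\alpha\,K+\sin\alpha\,R(\frac\pi2)(K)$. The same holds for
$K_\circ$. Hence $V=V_1+V_1^*$, where $V_1$ is a linear combination of rotated
copies of $V$ and $[P,V_1]=V_1$.

\emph{The form $V$ has a density.} Let $A$ and $A'$ be localized over intervals
with disjoint closures, and suppose that they and their adjoints preserve $\cQ$.
By \eqref{fsl}, $\Ad U(\Lambda_1(s))(A)$ commutes with $A'$ for small $s$. By
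\eqref{half}, its weak derivative on $\cQ$ is $i[K,A]$. So $[[K,A],A']=0$, and
it follows that $[[V_1,A],A']=0$. Take $A=e^{i\lambda P(f)}$ and differentiate
in $\lambda$ on $\cD$. We find that the form
\[
 F(f)\doteq[P(f),V_1]
\]
commutes with every smooth $A'$ localized over an interval whose closure is
disjoint from the support of $f$.

Let $e_n=e^{in\psi}$. By F3 the matrix elements of $F(e_n)$ grow at most
polynomially in $n$. Since $[P,F(e_n)]=(1-n)F(e_n)$, they in fact decrease
rapidly on $\cD$. So $F(f)$ converges, as $f$ tends to the delta function at
$0$, to a point field $F_0=\frac1{2\pi}\sum_nF(e_n)$, and
\[
 V_1=F(1)=F_0(e^{-i\psi})\,.
\]

\emph{The non-chiral part is a relevant scalar.} On forms of momentum one,
$\ad P$ is the identity. By Lemma~\ref{lm:point} we can therefore write
\[
 V_1=\sum_kp_k(\ad H)\,E_k(e^{-i\psi})\,,
\]
with finitely many non-zero polynomials $p_k$ and quasi-primary fields $E_k$
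whose lowest weight vectors $w_k$ are orthonormal. For chiral $E_k$ we may take
$p_k$ constant, and the unit field does not contribute. Recall that
\[
 \bigl\|(L^\pm_{-1})^nw_k/n!\bigr\|^2=\binom{2h_\pm+n-1}{n}\,,
\]
which is comparable to $n^{2h_\pm-1}$ if $h_\pm>0$. The terms of $V_1\Oo$ lie in
mutually orthogonal subrepresentations, and $V_1\Oo\in\cQ^*$. For non-chiral
$E_k$ this gives
\[
 \sum_{n\ge1}|p_k(2n+c_k)|^2\,n^{2(h_++h_-)-3}<\infty
\]
with a constant $c_k$. Hence $p_k$ is constant and $h_++h_-<1$. Taking hermitian
parts and using Lemma~\ref{lm:point}~$i.)$, we arrive at
\[
 V=\varphi_v(\sin)+\varphi_{v'}(\cos)+j(\cos)+j'(\sin)+V'\,,
\]
with $v,v'\in\cV$, hermitian currents $j,j'$, and $V'$ as in the statement.

Since $\Omega$ lies in the natural cone, its modular group commutes with
$\Theta$. Thus $\Theta V\Theta=-V$. We have $V'\Oo=0$, because a chiral field
of weight at least two creates no vectors of momentum $\pm1$. By \eqref{pct},
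\[
 0=(V+\Theta V\Theta)\Oo=2\varphi_{v'}(\cos)\Oo+2j'(\sin)\Oo\,.
\]
Lemma~\ref{lm:point}~$iii.)$ now yields $v'=0$ and $j'=0$.
\end{proof}

The terms $j(\cos)$ and $V'$ include the coupling to a constant electric field
and changes of the speed of light. They are excluded by the fact that two
modular groups differ by an \emph{inner} cocycle, which becomes invisible near
the edges of the wedge.

\begin{lemma}\label{lm:edge}
For all $\chi,\xi$ in a total subset of $\cD$,
\[
 \langle\chi,D(b)^{-1}(V)\,\xi\rangle\to0\qquad
 \text{as }b\to0\text{ and as }b\to\infty\,.
\]
\end{lemma}

\begin{proof}
Define $K_+$ by $e^{-2\pi K_+}=\Delta_{\omega,\Oo}$, and let
$\Gamma_s=e^{isK_+}e^{-isK_\circ}\in\M_1$ be the Connes cocycle. As $\Omega$
lies in the natural cone,
\[
 U(\Lambda_1(s))\,e^{-isK_\circ}=\Gamma_s\,\Theta\Gamma_s\Theta\,.
\]
The weak derivative of this family on $\cQ$ is $iV$. In the state $\Oo$, the
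operator $2\pi K_+$ has the finite mean $\Ent(\omega_\circ|\omega)$, and
$e^{-2\pi K_+}$ has mean one. Hence $\Oo$ belongs to the Hilbert space
$\mathcal F=\dom|K_+|^{1/2}$, and $\|(\Gamma_s-1)\Oo\|^2=o(s)$.

Consider the vectors $A\Oo$, where $A$ is an average of a smooth element of
$\M_1$ over the conformal boosts with a Gaussian weight. These vectors are total
in $\cD$. Since $A$ is entire for the modular group of $\Oo$, we also have
$A\Oo=A'\Oo$ with an entire element $A'\in\M_1'$. Let $\chi=A_1\Oo=A_1'\Oo$ and
$\xi=A_2\Oo=A_2'\Oo$ be of this form, and indicate the action of $D(b)$ by a
subscript~$b$. The dilations preserve $\M_1$ and commute with $K_\circ$.

Commuting $\Gamma_s$ with $A_j'$, and $\Theta\Gamma_s\Theta$ with $A_j$, we see
that both unitaries move $\chi_b$ and $\xi_b$ by $o(|s|^{1/2})$. Therefore
\begin{equation}\label{split}
 \langle\chi_b,(\Gamma_s\Theta\Gamma_s\Theta-1)\xi_b\rangle
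 =\langle\chi_b,(\Gamma_s-1)\xi_b\rangle
 +\overline{\langle\Theta\chi_b,(\Gamma_s-1)\Theta\xi_b\rangle}+o(s)\,.
\end{equation}
The first term equals $\langle X_b\Oo,(e^{isK_+}-1)\Oo\rangle$, where
$X=A_2'^*A_1'\in\M_1'$. We have
\[
 \|(e^{isK_+}-1)X_b\Oo\|\le|s|\,\|[K_\circ,X]\|+\|X\|\,\|(e^{isK_+}-1)\Oo\|\,.
\]
The expression $\|\eta\|^2+\int_0^1\|(e^{isK_+}-1)\eta\|^2s^{-2}\,\rd s$ is
equivalent to the squared norm of $\mathcal F$. So the vectors $X_b\Oo$ are
bounded in $\mathcal F$, uniformly in $b$. The derivative of the first term at
$s=0$ is thus $i\langle X_b\Oo,K_+\Oo\rangle$, in the sense of forms.

As $b\to0$ or $b\to\infty$, the dilations $U_\circ(D(b))$ converge weakly to the
projection onto $\Oo$. Hence $X_b\Oo\to\omega_\circ(X)\Oo$ weakly in $\cH$, and
by boundedness also weakly in $\mathcal F$. The derivative of the first term in
\eqref{split} therefore converges to
$i\langle\chi,\xi\rangle\langle\Oo,K_+\Oo\rangle$. The same argument, with
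$\Theta A_j\Theta$ in place of $A_j'$, shows that the derivative of the second
term converges to the negative of this number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:class}]
By Theorem~\ref{th:HK}, each $\Omega_v$ is an ultraviolet finite deformation. It
determines $U_v$, and hence $\varphi_v(\sin)$ by \eqref{generator}. By
Lemma~\ref{lm:point}, $\varphi_v(\sin)\Oo$ vanishes only for $v=0$. So the map
is injective.

Let $\Omega$ be any ultraviolet finite deformation, and decompose $V$ as in
Lemma~\ref{lm:density}. Let $\delta_b$ denote the action of $D(b)$ on $S^1$. For
a quasi-primary field $E$ with $h_++h_-=d$ one has
\[
 D(b)^{-1}(E(f))=E(f_b)\,,\qquad f_b=(\delta_b')^{1-d}\,f\circ\delta_b\,.
\]
We apply this to the three terms of $V$. If $0<d<1$, then $f_b\to0$ in $L^1$
both for $b\to0$ and for $b\to\infty$. If $d=1$ and $f=\cos$, then $f_b$ tends
in $L^1$ to $1$ and to $-1$, respectively. If $d\ge2$ is an integer and
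$f=e^{\pm i\psi}$, then with $x=\tan(\psi/2)$,
\[
 f_b=b^{1-d}(1+x^2)^{1-d}(1+b^2x^2)^{d-2}(1\pm ibx)^2
\]
is a Laurent polynomial in $b$. By Lemma~\ref{lm:edge}, the Laurent polynomial
$\langle\chi,D(b)^{-1}(V')\xi\rangle$ thus tends to $-\langle\chi,j(1)\xi\rangle$
at zero and to $+\langle\chi,j(1)\xi\rangle$ at infinity. It must be constant,
and the constant is zero. Hence $V'=0$ and $j(1)=0$. By assumption $j=0$, and we
conclude that
\[
 K=K_\circ+\varphi_v(\sin)
\]
as forms on $\cD$, and by continuity on $\cQ$.

By Lemma~\ref{lm:entropy}, $\Omega\in\cQ$. Since $\Omega$ is invariant under its
own modular group, $\langle\Omega,K\xi\rangle=0$ for all $\xi\in\cQ$. The
representation $U_v$ preserves $\cQ$, so \eqref{generator} gives
\[
 \partial_s\langle\Omega,U_v(\Lambda_1(s))\xi\rangle
 =i\langle\Omega,K\,U_v(\Lambda_1(s))\xi\rangle=0\,.
\]
Thus $\Omega$ is invariant under the boosts $U_v(\Lambda_1(s))$. By
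Theorem~\ref{th:HK}~$iv.)$ it is a multiple of $\Omega_v$. Both are unit vectors
in the natural cone, so $\Omega=\Omega_v$.
\end{proof}

The condition on the currents is empty if there are none, as in the minimal
models. It holds in the Wess-Zumino-Witten models, where the charges act
faithfully on the vectors of energy one. Reading off the spectrum of $H$, we
obtain:

\begin{corollary}
The ultraviolet finite deformations form
\begin{itemize}
\item[$i.)$] a one-parameter family for the Ising model, generated by the spin
field of dimension $1/8$;
\item[$ii.)$] a three-parameter family for the tricritical Ising model,
generated by the fields of dimensions $3/40$, $1/5$ and $7/8$;
\item[$iii.)$] a four-parameter family for the $SU(2)$ model at level one,
generated by the four fields of dimension $1/2$.
\end{itemize}
The $E_8$ model at level one has no ultraviolet finite deformation other than
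$\Oo$.
\end{corollary}

\section{Summary}

J\"akel and Mund \cite{JM} reduced the construction of interacting theories on
de Sitter space to the choice of a single vector. For rational conformal nets we
have found all ultraviolet finite choices, subject to the condition on the
currents in Theorem~\ref{th:class}. They are labelled by the scalar primary
fields of dimension less than one, and each of them gives a Haag-Kastler net
with a unique vacuum. This carries out the programme of \cite{JT}, for a class
of models most of which are not defined in terms of a free field. It also shows
that the local interaction density, and the finiteness of the number of coupling
constants, are consequences of causality, Lorentz symmetry, the KMS condition
and the regularity required in Definition~\ref{def:def}.

Relevant fields of dimension $1\le d<2$ require renormalization, and by
Theorem~\ref{th:class} they cannot generate ultraviolet finite deformations. We
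have not treated them. Nor does the classification apply to the massive free
field used in \cite{JM}, which is not conformal. Finally, we do not know whether
condition $b.)$ of Definition~\ref{def:def} already follows from condition
$a.)$.

\end{document}
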